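\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\T}{\mathsf T}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Approximating Independent Sets Without Hierarchies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Lovett recently proved that in an $N$-vertex graph with an independent set of
size $2^{-t}N$, one of size $2^t$ can be found in deterministic time
$N^{O(t)}$, provided $t\le c(\log N)^{1/3}$. His proof repeatedly conditions a
solution of the Lasserre hierarchy. We give a shorter proof with no hierarchy,
pseudo-distributions or conditioning. We minimize an entrywise $p$-norm over the
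basic semidefinite relaxation. Either the minimizer rounds to a large sparse
set, or the gradient at the minimizer gives a density increment for the unknown
independent set.

The proof works in the larger range $t\le\frac14\sqrt{\log N}$. It also yields
a randomized polynomial time algorithm with approximation ratio
$N/2^{\Omega(\sqrt{\log N})}$.
\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be a simple graph with $N$ vertices and independence number
$\alpha(G)$. We seek an independent set whose size is within a small ratio of
$\alpha(G)$. A single vertex achieves ratio $N$, and the question is how much
of this can be saved. All logarithms are to base two.

\paragraph{Polynomial time approximation.}
Feige's algorithm~\cite{Fei04} has ratio $O(N(\log\log N)^2/(\log N)^3)$.
By the work of H\aa stad~\cite{Has99} and Zuckerman~\cite{Zuc07}, ratio
$N^{1-\eps}$ is NP-hard for each fixed $\eps>0$.

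\paragraph{Quasi-polynomial time approximation.}
Khot and Ponnuswami~\cite{KP06} showed that ratio $N/2^{(\log N)^{3/4+\eps}}$
is already hard, unless NP has randomized quasi-polynomial time algorithms.
Lovett~\cite{Lov26} recently achieved ratio $N/2^{\Omega((\log N)^{1/3})}$ in
quasi-polynomial time. We give a simpler proof of his theorem, in the following
stronger form.

\begin{theorem}[Large independent sets]\label{thm:ind}
For every integer $1\le t\le\frac14\sqrt{\log N}$, given a graph with
$\alpha(G)\ge2^{-t}N$, one can find an independent set of at least $2^t$
vertices in deterministic time $N^{O(t)}$.
\end{theorem}

Theorem~1.1 of~\cite{Lov26} is the same statement for $t\le c(\log N)^{1/3}$.
Either theorem gives approximation ratio $N/2^t$, since a single vertex achieves
this ratio when $\alpha(G)<2^{-t}N$.

\paragraph{Large sparse sets.}
Like Lovett, we first look for a set that spans few edges. The edge density of a
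nonempty set $U\subseteq V$ is $d(U)=2|E(G[U])|/|U|^2$.

\begin{theorem}[Large sparse sets]\label{thm:sparse}
For all integers $t,h\ge1$, given a graph with $\alpha(G)\ge2^{-t}N$, one can
find in deterministic time $N^{O(t)}$ a nonempty set $U\subseteq V$ with
\[
  |U|\ge2^{-2(t+1)(h+1)}N,\qquad d(U)\le2^{-h}.
\]
\end{theorem}

This strengthens Theorem~1.2 of~\cite{Lov26}, where the size bound is
$2^{-O(t^2h)}N$. The passage to an independent set is the standard one, also
used there.

\begin{proof}[Proof of Theorem~\ref{thm:ind} given Theorem~\ref{thm:sparse}]
With $h=t+1$ we get $|U|\ge2^{-12t^2}N\ge2^{t+1}$ and $d(U)\le2^{-t-1}$.
Give each $u\in U$ the weight $1/(1+\deg_{G[U]}u)$. By convexity, the total
weight is at least $|U|/(1+d(U)|U|)\ge2^t$. Now repeatedly pick a vertex of
least degree in what remains of $G[U]$, and remove it and its neighbors. Each
step removes weight at most $1$, so we pick at least $2^t$ pairwise nonadjacent
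vertices.
\end{proof}

\subsection{Proof overview}

Fix a large independent set $I$. The basic relaxation replaces the pair
$(\one_I,\one_I\one_I^\T)$ by a vector $x$ and a matrix $X\succeq xx^\T$ that
vanishes on the edges. The proof consists of two lemmas about such pairs.

\paragraph{Rounding.}
If the entrywise $p$-norm of $X$ is within a factor $\sqrt2$ of that of
$xx^\T$, then the vertex weights $x(u)^p$ span few edges, and they round to a
sparse set. Here $p$ is about $2h$.

\paragraph{Density increment.}
Suppose we know a function $f$ that correlates with $I$. Among the pairs in
which $x$ correlates with $f$, take the one minimizing the norm of $X$. If the
rounding lemma does not apply, then this minimum is large, and optimality forces
the gradient to be large on $I\times I$. Hence a row of the gradient, or the
vector of its row norms, improves the correlation by a constant factor. We try
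all $N+1$ candidates. Correlation starts at $2^{-t}$ and never exceeds $1$, so
the search has depth $O(t)$.

\subsection{Related work}

\paragraph{Lovett's proof.}
The only earlier proof we know is that of~\cite{Lov26}. It conditions a
distribution on independent sets, tracks a shrinking set of vertices whose
marginals exceed a growing threshold, and then transfers each step to
pseudo-distributions at level $\Theta(t)$ of the Lasserre hierarchy. We need
none of these steps. We argue about one actual independent set and $N\times N$
matrices, and the size of $U$ comes from one application of H\"older's
inequality. Since no size is lost from round to round, $t^2h$ becomes $th$.

\paragraph{Odd moments.}
We keep one central idea of~\cite{Lov26}: an odd entrywise power of a covariance
matrix has nonnegative mean, although the edges contribute negatively. Lovett
traces this idea, and the density increment strategy, to Kelley and
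Meka~\cite{KM23} and Kelley, Lovett and Meka~\cite{KLM24}; see
also~\cite{JMTZ25}. He divides the covariance by the marginals and splits its
entries by size. We multiply by the marginals, after which the inequality
$a(b-a)\le b^2/4$ handles all entries at once.

\paragraph{Norm minimization.}
Our relaxation is a weak form of Lov\'asz's~\cite{Lov79}. Minimizing a norm over
a relaxation, so that the minimizer correlates with every true solution, is a
known technique in list decoding~\cite{KKK19,RY20}. Buhai, Kothari and
Steurer~\cite{BKS23} apply it to semi-random planted cliques. These works use it
within the sum-of-squares hierarchy, whereas we iterate it in place of the
hierarchy.

\subsection{Open problems}

Can Theorem~\ref{thm:ind} be proved with no convex programming at all? Can its
exponent $1/2$ be improved? Tulsiani's integrality gap of
$N/2^{O(\sqrt{\log N\log\log N})}$ for the Lasserre hierarchy~\cite{Tul09}
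suggests that an improvement would need different methods.

\paragraph{Paper organization.}
Section~\ref{sec:proof} contains the whole proof of Theorem~\ref{thm:sparse}.
Section~\ref{sec:more} records some by-products, and Section~\ref{sec:ai}
explains the role of AI.

\section{Finding large sparse sets by norm minimization}\label{sec:proof}

\paragraph{Notation and definitions.}
Let $\ell$ be the odd number in $\{h,h+1\}$, and put $p=2\ell$ and $q=p/(p-1)$.
Vectors are real functions on $V$, and matrices are real functions on
$V\times V$. For both, powers are entrywise, and inner products and norms are
averages over the entries. For example,
\[
  \ip fx=\E_u f(u)x(u),\qquad \|X\|_p^p=\E_{u,v}X(u,v)^p .
\]
Let $A$ be the adjacency matrix of $G$, and write $e(w)=\ip A{ww^\T}$. Let $K$ be
the set of pairs $(x,X)$, with $X$ symmetric, such that
\[
  X\succeq xx^\T,\qquad X(u,u)\le1\ \text{ for }u\in V,\qquad
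  X(u,v)=0\ \text{ for }uv\in E.
\]
The first condition is equivalent to
$\left(\begin{smallmatrix}1&x^\T\\x&X\end{smallmatrix}\right)\succeq0$. So $K$ is
closed and convex, and all entries of its members lie in $[-1,1]$. For the
analysis, fix an independent set $I$ with $|I|\ge2^{-t}N$ and put
$Y=\one_I\one_I^\T$. Then $(\one_I,Y)\in K$.

\subsection{Rounding a flat pair}

Call $(x,X)\in K$ \emph{flat} if $\|X\|_p\le\sqrt2\,\|x\|_p^2$.

\begin{lemma}[Flat pairs give sparse sets]\label{lem:round}
From a flat pair with $x\ne0$, one can compute in polynomial time a set $U$ with
$|U|\ge\frac12\|x\|_p^pN$ and $d(U)\le2^{-\ell}$.
\end{lemma}

\begin{proof}
Let $w=x^p\in[0,1]^V$ and $m=\E_uw(u)=\|x\|_p^p$. Since $X\succeq xx^\T$, the
matrix
\[
  M(u,v)=x(u)x(v)\bigl(X(u,v)-x(u)x(v)\bigr)
\]
is the Gram matrix of some vectors $z_u$. Hence
$\E_{u,v}M(u,v)^\ell=|\E_uz_u^{\otimes\ell}|^2\ge0$. On edges,
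$M(u,v)^\ell=-w(u)w(v)$. Elsewhere $M(u,v)^\ell\le4^{-\ell}X(u,v)^p$, because
$a(b-a)\le b^2/4$ and $\ell$ is odd. Averaging and using flatness gives
\[
  e(w)\le4^{-\ell}\|X\|_p^p\le2^{-\ell}m^2 .
\]

Thus the function $y\mapsto2^{-\ell}m\,(2\,\E_uy(u)-m)-e(y)$ is nonnegative at
$w$. It is affine in each coordinate, since $A$ has zero diagonal. As in the
method of conditional expectations, move the coordinates of $w$ to $0$ or $1$,
one at a time, without decreasing the function. We reach the indicator of a set
$U$, and $\rho=|U|/N$ satisfies
\[
  0\le e(\one_U)\le2^{-\ell}m(2\rho-m)\le2^{-\ell}\rho^2 .
\]
Therefore $\rho\ge m/2$ and $d(U)=e(\one_U)/\rho^2\le2^{-\ell}$.
\end{proof}

\subsection{Increasing correlation using the gradient}

A \emph{test} is a vector $f$ with $\|f\|_q\le1$. Its \emph{score} is
$s(f)=\ip f{\one_I}$, which is at most $1$ by H\"older's inequality. For a test
$f$ and a number $\beta>0$, consider the convex program
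\begin{equation}\label{eq:program}
  \text{minimize }\ \|X\|_p^p\quad\text{subject to}\quad
  (x,X)\in K,\quad\ip fx\ge\beta .
\end{equation}
Every feasible pair has $\|x\|_p\ge\beta$, again by H\"older's inequality. In
particular $X\ne0$, and the normalized gradient $F=(X/\|X\|_p)^{p-1}$ has
$\|F\|_q=1$. Factor it as
\[
  F(u,v)=g(u)f_u(v),\qquad\text{where }g(u)=\|F(u,\cdot)\|_q ,
\]
taking $f_u=0$ if $g(u)=0$. Then $g$ and all the $f_u$ are tests. We call these
$N+1$ tests the \emph{children} of $X$.

\begin{lemma}[Flatness or a better test]\label{lem:step}
Suppose $s(f)\ge\beta$, and let $(x,X)$ be optimal for~\eqref{eq:program}. Then
either $(x,X)$ is flat, or some child of $X$ has score greater than
$2^{1/4}\beta$.
\end{lemma}

\begin{proof}
The pair $(\one_I,Y)$ is feasible, so the derivative of the objective in the
direction of this pair is nonnegative. That is, $\ip{X^{p-1}}{Y-X}\ge0$, or
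equivalently $\ip FY\ge\|X\|_p$. On the other hand, let $\sigma$ be the largest
score of a child. Since $g\ge0$,
\begin{equation}\label{eq:rows}
  \ip FY=\E_u\bigl[\one_I(u)\,g(u)\,s(f_u)\bigr]\le s(g)\,\sigma\le\sigma^2 .
\end{equation}
If the pair is not flat, then
$\sigma^2\ge\|X\|_p>\sqrt2\,\|x\|_p^2\ge\sqrt2\,\beta^2$.
\end{proof}

\subsection{Searching over tests}

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
It suffices to find $U$ with $|U|\ge2^{-(t+1)p}N$ and $d(U)\le2^{-\ell}$. A
single vertex will do if $N\le2^{(t+1)p}$, so we may assume $t,p\le\log N$. Run
the following procedure, starting with $f=\one_V$ and $\beta=2^{-t}$.
\begin{quote}
$\textsc{Search}(f,\beta)$: If $\beta>1$ or~\eqref{eq:program} is infeasible,
return. Otherwise solve~\eqref{eq:program}. If the solution $(x,X)$ is flat,
output the set from Lemma~\ref{lem:round} and stop the whole algorithm. If not,
call $\textsc{Search}(f',1.1\beta)$ for each child $f'$ of $X$.
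\end{quote}
Since $1.1^8>2$, the recursion has depth at most $8t$ and makes $N^{O(t)}$ calls.
Say that a call is \emph{good} if $s(f)\ge\beta$. The first call is good. A good
call has $\beta\le1$ and a feasible program, so by Lemma~\ref{lem:step} it either
outputs a set or has a good call among its successors. Hence some set $U$ is
output. Whichever call outputs it, Lemma~\ref{lem:round} gives
$d(U)\le2^{-\ell}$ and $|U|\ge\frac12\beta^pN\ge2^{-(t+1)p}N$.

\smallskip\noindent\emph{Finite precision.}
It remains to implement each call in polynomial time. We use the standard
guarantee for the ellipsoid method~\cite[Chapters 3 and 4]{GLS88}. Let
$C\subseteq[-1,1]^n$ be a closed convex set that contains a ball of a given
radius $r$ and has an exact polynomial time separation oracle. Let
$\phi:[-1,1]^n\to[0,1]$ be convex, with value and gradient computable in
polynomial time. Then a rational point of $C$ with $\phi\le\min_C\phi+\eps$ can
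be found deterministically, in time polynomial in the input size and
$\log(1/(r\eps))$.

Relax the last constraint of~\eqref{eq:program} to $\ip fx\ge0.99\beta$. Gaussian
elimination provides the separation oracle. In its free coordinates, $K$ contains
the Euclidean ball of radius $1/4$ around $(0,\frac12\mathrm{Id})$. In a good
call, shrinking this ball towards $(\one_I,Y)$ by the factor $\beta/200$ gives a
feasible ball. So we take $r=\beta/800$ and $\eps=\eta^2$, where
$\eta=\beta^{2p}/(300p)$, and abandon any call that finds no feasible pair within
the time bound. A flat pair still gives
$|U|\ge\frac12(0.99\beta)^pN\ge2^{-(t+1)p}N$.

If a good call finds a pair that is not flat, then
$\|X\|_p>\sqrt2(0.99\beta)^2>1.38\beta^2$. Near-optimality and Taylor's theorem
give
\[
  -\eta^2\le\|X+\eta(Y-X)\|_p^p-\|X\|_p^p
  \le\eta p\ip{X^{p-1}}{Y-X}+2p^2\eta^2 .
\]
Hence $\ip{X^{p-1}}Y\ge\|X\|_p^p-3p\eta\ge0.99\|X\|_p^p$, and so
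\begin{equation}\label{eq:approx}
  \ip FY>1.36\beta^2 .
\end{equation}
By~\eqref{eq:rows}, some child has score above $1.16\beta$. Finally, round the
entries of all children towards zero, to multiples of $2^{-2t-7}$. They remain
tests, have $O(\log N)$ bits per entry, and lose at most $\beta^2/100$ in score.
So one of the recursive calls is still good.
\end{proof}

\section{Further consequences}\label{sec:more}

Nothing in this section is needed for Theorems~\ref{thm:ind}
and~\ref{thm:sparse}.

\begin{corollary}[Polynomial time]\label{cor:poly}
The independent set in Theorem~\ref{thm:ind} can be found in deterministic time
$2^{O(t^3)}N^{O(1)}$, or with probability at least $1/2$ in time
$2^{O(t^2)}N^{O(1)}$. Thus polynomial time suffices for approximation ratio
$N/2^{\Omega((\log N)^{1/3})}$ deterministically, and for ratio
$N/2^{\Omega(\sqrt{\log N})}$ with randomness.
\end{corollary}

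\begin{proof}
For the first bound, use the familiar device of splitting $V$ into blocks
(see~\cite{BR90,Fei04}), here of sizes between $2^{16t^2}$ and $2^{16t^2+1}$.
The set $I$ has density at least $2^{-t}$ in some block, so it suffices to run
the algorithm of Theorem~\ref{thm:ind} on each block.

For the second bound, follow one random branch of \textsc{Search}. Move to $f_u$
with probability $g(u)/(2N)$, and to $g$ with the remaining probability, which is
at least $1/2$. Consider a good call whose pair is not flat. A child with score
at least $1.11\beta$ before rounding leads to a good call. Suppose $g$ is not
such a child, and let $B=\{u:s(f_u)\ge1.11\beta\}$. Scores are at most $1$,
so~\eqref{eq:approx} and the identity in~\eqref{eq:rows} give
\[
  1.36\beta^2<(1.11\beta)^2+\ip g{\one_B}.
\]
Thus $\ip g{\one_B}\ge\beta^2/10$, even after $g$ is rounded. In either case the
next call is good with probability at least $4^{-t}/20$. A branch therefore
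succeeds with probability $2^{-O(t^2)}$, and $2^{O(t^2)}$ trials suffice.
\end{proof}

\paragraph{Rounding the hierarchy in one step.}
If one takes the Lasserre hierarchy and its conditioning rules as given,
Lemma~\ref{lem:round} also removes the iteration from Lovett's argument. Take a
level-$(2t+5)$ solution with average marginal at least $2^{-t-1}$. For each set
$S$ of at most $2t+3$ vertices with positive pseudo-marginal, let
$(x_S,X_S)\in K$ be the first and second moments conditioned on containing $S$.
Choose $S$ to maximize $2^{-|S|/2}\|x_S\|_p$. Comparison with the empty set gives
$\|x_S\|_p\ge2^{-t-1}$ and $|S|\le2t+2$. Row $u$ of $X_S$ is zero or equals
$x_S(u)\,x_{S\cup\{u\}}$, so by maximality its $p$-norm is at most
$\sqrt2\,x_S(u)\|x_S\|_p$. Hence $(x_S,X_S)$ is flat.

\section{AI methodology}\label{sec:ai}

The proofs and the text were produced by an AI system, Claude, which was given
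\cite{Lov26} and asked for a simpler proof. It first found
Lemma~\ref{lem:round} and the one-step rounding above, and then replaced the
hierarchy by Lemma~\ref{lem:step}. The proofs have not been machine-checked.

\end{document}
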